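\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ee}{\epsilon}
\newcommand{\oo}{\omega}
\newcommand{\cH}{c_{\mathrm{HZ}}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\par\nopagebreak\smallskip\noindent\ignorespaces}

\begin{document}

\title{On the squeezing of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
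Let $K$ be any convex body in $\RR^{2n}$ and let $c$ be its Hofer--Zehnder
capacity. We show that $K$ embeds symplectically into every cylinder of capacity
larger than $40c$, and that every normalized symplectic capacity of
$K\times\RR^{2n}$ lies between $c/5$ and $4c$. Up to a universal factor, the
Nonsqueezing Theorem in dimension $4n$ is therefore the only obstruction to
squeezing $K$. No symmetry of $K$ is assumed, and linear maps do not suffice.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $\oo=\sum_i dx_i\wedge dy_i$ be the usual symplectic form on $\RR^{2n}$. We
write $B^{2n}(a)$ for the closed ball of radius $\sqrt{a/\pi}$ and
$Z^{2n}(a)=B^2(a)\times\RR^{2n-2}$ for the corresponding cylinder. Symplectic
embeddings of a set are understood to be defined on a neighbourhood of it. The
{\it Gromov width}\, and the {\it cylindrical capacity}\, of $X\subset\RR^{2n}$ are
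\begin{align*}
c_B(X)&=\sup\,\{a\mid B^{2n}(a)\text{ embeds symplectically into }X\},\\
c_Z(X)&=\inf\,\{a\mid X\text{ embeds symplectically into }Z^{2n}(a)\}.
\end{align*}
Gromov's Nonsqueezing Theorem \cite{G} is the inequality $c_B\le c_Z$, and every
normalized symplectic capacity lies between these two numbers.

How much rigidity is there beyond this inequality? McDuff \cite{M} asked whether a
large symplectic ball in $Z^{2n}(\pi)$ must meet one of the discs
$D_x=B^2(\pi)\times\{x\}$ in a set of large area, and Schlenk \cite{S} showed that
all these sections can be arbitrarily small. His balls are far from convex. They
have to be: we shall see in Section 5 that McDuff's question has a positive answer
for the convex hull of the ball. It is thus among {\it convex bodies}, the compact
convex sets with non-empty interior, that we compare the different ways of
measuring symplectic size.

A starshaped domain can resist squeezing although it contains only tiny symplectic
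balls \cite{He}. For convex bodies it was long conjectured that $c_B=c_Z$, until
Haim-Kislev and Ostrover \cite{HKO} found a counterexample. What survives is the
question whether
\begin{equation}\label{e:question}
c_Z(K)\,\le\, C\,c_B(K)
\end{equation}
for all convex bodies $K$, with a constant $C$ independent of the dimension; see
\cite[Problem 1.4]{He}, \cite[Problem 8]{CHLS}, \cite[Section 5]{O} and \cite{GO}.
Viterbo \cite{V} obtained the factor $4n^2$. The Hofer--Zehnder capacity $\cH(K)$,
which for smooth $K$ is the least action of a closed characteristic on
$\partial K$, divides the question into two halves: to squeeze $K$ into a cylinder
of capacity about $\cH(K)$, and to find a ball of about this capacity in $K$.

The first half has been solved in two cases. Gluskin and Ostrover \cite{GO} proved
$c_Z(K)\le4\cH(K)$ for $K=-K$ by means of linear maps, and Abbondandolo, Edtmair
and Kang \cite{AEK} proved $c_Z=\cH$ for convex bodies in $\RR^4$ by means of
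holomorphic curves. We solve it in general.

\begin{theorem}\label{t:11}
Every convex body $K\subset\RR^{2n}$ satisfies
\[
\cH(K)\,\le\, c_Z(K)\,\le\,40\,\cH(K).
\]
\end{theorem}

\noindent
The displacement energy of a convex body lies between $\cH$ and $c_Z$, see
\cite[Chapter 5]{HZ}, so it obeys the same bounds. Theorem \ref{t:11} is a
nonlinear phenomenon. In Section 5 we give convex bodies in $\RR^{2n}$ whose
cylindrical capacity is $O(1/\log n)$, while all their linear symplectic shadows
have area larger than $2$.

As to the second half, the recent preprint \cite{OAI} shows that $c_B=4$ for the
Lagrangian product of a centrally symmetric body and its polar. We obtain large
balls for all convex bodies, at the price of a stabilization.

\begin{theorem}\label{t:12}
For every convex body $K\subset\RR^{2n}$ and every $m\ge n$,
\[
\tfrac15\,\cH(K)\,\le\, c_B\left(K\times\RR^{2m}\right)\,\le\,
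c_Z\left(K\times\RR^{2m}\right)\,\le\,4\,\cH(K).
\]
\end{theorem}

\noindent
The stabilized form of \eqref{e:question} thus holds with $C=20$. Moreover, the
two theorems together give
\begin{equation}\label{e:converse}
c_B\left(K\times\RR^{2n}\right)\,\le\, c_Z(K)\,\le\,
200\,c_B\left(K\times\RR^{2n}\right).
\end{equation}
The left inequality is the Nonsqueezing Theorem in dimension $4n$. The right one
is a converse: if that theorem does not forbid an embedding of $K$ into
$Z^{2n}(a)$, then $K$ does embed into every cylinder of capacity larger than
$200a$. We do not settle \eqref{e:question} itself for all convex bodies. We prove
it for those which have one roughly symmetric Lagrangian shadow, see Corollary
\ref{c:24}.

\section{Results}

\noindent
We first fix the description of $\cH$ that will be used. For a convex body $K$ and
a piecewise smooth path $\gamma$ in $\RR^{2n}$ put
\[
h(v)=\max_{z\in K}\oo(z,v),\qquad
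\ell(\gamma)=\int h(\dot\gamma)\,dt,\qquad
A(\gamma)=\tfrac12\int\oo(\gamma,\dot\gamma)\,dt .
\]
We call $\ell(\gamma)$ the {\it length}\, and $A(\gamma)$ the {\it action}\, of
$\gamma$. The function $h$ is sublinear, but in general $h(-v)\neq h(v)$. If
$\partial K$ is smooth, a {\it closed characteristic}\, is a smooth immersed loop
$\gamma$ in $\partial K$ with $h(\dot\gamma)=\oo(\gamma,\dot\gamma)$. For such a
loop, $\ell(\gamma)=2A(\gamma)$. If $\partial K$ is smooth and positively curved,
then there is a closed characteristic of action $\cH(K)$, and Clarke's dual action
principle \cite{C} gives
\begin{equation}\label{e:clarke}
\cH(K)\,=\,\inf\left\{\frac{\ell(\gamma)^2}{4A(\gamma)}\;\Big|\;
\gamma\text{ a loop with }A(\gamma)>0\right\};
\end{equation}
see \cite[Sections 1.5 and 3.5]{HZ}, and \cite{AM,AK} for this form of the
principle. Both sides of \eqref{e:clarke} are monotone, translation invariant and
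$2$-homogeneous in $K$. They are therefore continuous in the Hausdorff metric, and
\eqref{e:clarke} holds for all convex bodies.

The upper bounds in Theorems \ref{t:11} and \ref{t:12} are realized by globally
defined maps.

\begin{theorem}\label{t:21}
Let $K\subset\RR^{2n}$ be a convex body.
\begin{itemize}
\item[(i)] If $a>4\cH(K)$ and $I$ is a compact interval, then a symplectomorphism
of $\RR^{2n+2}$ maps $K\times I\times\RR$ into $Z^{2n+2}(a)$.
\item[(ii)] If $a>40\cH(K)$, then a symplectomorphism of $\RR^{2n}$ maps $K$ into
$Z^{2n}(a)$.
\end{itemize}
\end{theorem}

\noindent
Assertion (ii) implies Theorem \ref{t:11}. Since $\RR^2$ is symplectomorphic to
$]0,1[\,\times\RR$, assertion (i) implies the last inequality in Theorem
\ref{t:12}.

For the lower bounds we replace the loops in \eqref{e:clarke} by chords. Relative
invariants of this kind have been studied in \cite{LR,JL}.

\begin{definition}
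Assume that $0\in\Int K$, and let $L$ be a linear Lagrangian subspace. A {\it
chord}\, is a piecewise smooth path with both ends on $L$, and
\[
c_L(K)\,=\,\inf\left\{\frac{\ell(\gamma)^2}{4A(\gamma)}\;\Big|\;
\gamma\text{ a chord with }A(\gamma)>0\right\}.
\]
\end{definition}

\noindent
This number is positive by the isoperimetric inequality, since $h$ is comparable
to the Euclidean norm and segments in $L$ have no action.

\begin{theorem}\label{t:23}
For every convex body $K$ with $0\in\Int K$ and every linear Lagrangian subspace
$L$ we have $c_B(K)\ge\frac15\,c_L(K)$.
\end{theorem}

\noindent
Let $\iota(x,y)=(x,-y)$. By a {\it Lagrangian shadow}\, of $K$ we mean its image in
$\RR^{2n}/L$ for a Lagrangian subspace $L$. A convex body is {\it
$\alpha$-symmetric}\, if one of its translates $P$ satisfies $-P\subset\alpha P$.

\begin{corollary}\label{c:24}
Let $K\subset\RR^{2n}$ be a convex body.
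\begin{itemize}
\item[(i)] $c_B(K\times\iota K)\ge\frac15\,\cH(K)$.
\item[(ii)] If some Lagrangian shadow of $K$ is $\alpha$-symmetric, then
\[
\cH(K)\le5(1+\alpha)^2c_B(K)\quad\text{and}\quad
c_Z(K)\le200(1+\alpha)^2c_B(K).
\]
\end{itemize}
\end{corollary}

\noindent
Assertion (i) implies the first inequality in Theorem \ref{t:12}. The hypothesis
of (ii) holds with $\alpha=1$ if $K$ is invariant under $\iota$ or under $-id$, and
also if $K$ is the Lagrangian product of a centrally symmetric body with an
arbitrary one. By \eqref{e:converse}, what remains of \eqref{e:question} is exactly
the following.

\begin{question}
Is there a universal constant $C$ such that
$c_B(K\times\RR^{2n})\le C\,c_B(K)$ for all convex bodies $K\subset\RR^{2n}$?
\end{question}

\noindent
The example in \cite{HKO} rests on the volume obstruction, which disappears after
stabilization. This suggests

\begin{question}
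Do $c_B(K\times\RR^{2m})$ and $c_Z(K\times\RR^{2m})$ both converge to $\cH(K)$ as
$m\to\infty$?
\end{question}

\noindent
Sections 3 and 4 contain the proofs of Theorems \ref{t:21} and \ref{t:23}. In
Section 5 we turn to linear shadows and to McDuff's question.

\section{Proof of Theorem \ref{t:21}}

\noindent
As in \cite{S}, we use the unbounded direction of a strip to make sections small.
Our sections are taken with lines rather than with planes. The coordinate along
the strip serves as a clock, and at time $t$ we look at $K$ in a frame attached to
the point $\gamma(t)$ of a closed characteristic. In this frame $K$ is bounded from
only one side in the direction of $\gamma(t)$. However, the motion of the frame
bends $K$ into a parabola in this direction, and then a one-sided bound is enough.

We write $(u,v,\xi)$ for the points of $\RR^2\times\RR^{2n}$.

\begin{proposition}\label{p:31}
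Let $K\subset\RR^{2n}$ be a convex body with smooth, positively curved boundary,
let $c=\cH(K)$, and let $\ee>0$. There is a symplectomorphism of $\RR^{2n+2}$ which
maps $K\times[0,\ee]\times\RR$ into
\[
\left\{(u,v,\xi)\mid-\ee\le u\le2+2\ee,\ |v|\le c\right\}.
\]
\end{proposition}

\begin{proof}
On the source we use coordinates $(z,\rho,t)\in\RR^{2n}\times\RR^2$, with
symplectic form $\oo+d\rho\wedge dt$. We put $X=K\times[0,\ee]\times\RR$.

\head{Step 1. Centring a closed characteristic}
Let $\gamma$ be a closed characteristic of action $c$. For $o\in K$ the function
$\frac1{2c}\,\oo(\gamma-o,\dot\gamma)$ is non-negative and has integral $1$. Hence
\[
o\,\longmapsto\,\frac1{2c}\int\gamma(t)\,\oo\big(\gamma(t)-o,\dot\gamma(t)\big)\,dt
\]
is an affine map from $K$ to $K$, and it has a fixed point $o$. This point is the
barycentre of a measure on $K$ which is not a point mass. As $K$ is strictly
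convex, $o\in\Int K$. We translate so that $o=0$. Then
$\oo(\gamma,\dot\gamma)=h(\dot\gamma)>0$, and we can parametrize $\gamma$ as a
$2c$-periodic map on $\RR$ with
\begin{equation}\label{e:gamma}
\oo(\gamma,\dot\gamma)=1,\qquad\int_0^{2c}\gamma(t)\,dt=0 .
\end{equation}
We claim that for all $z\in K$ and $t\in\RR$,
\begin{equation}\label{e:bounds}
\oo\big(z,\dot\gamma(t)\big)\le1,\qquad\big|\oo\big(\gamma(t),z\big)\big|\le c .
\end{equation}
The first inequality holds because $h(\dot\gamma)=1$. It says that the function
$F(t)=\oo(\gamma(t),z)$ satisfies $\dot F\ge-1$, so that
\[
F(t-s)-s\,\le\,F(t)\,\le\,F(t+s)+s\qquad\text{for }s\ge0 .
\]
By \eqref{e:gamma} the mean value of $F$ is zero. Averaging over $s\in[0,2c]$ gives
the second inequality.

\head{Step 2. The moving frame}
By \eqref{e:gamma} the vectors $\gamma(t),\dot\gamma(t)$ form a symplectic basis of
a plane. The symplectic complements of these planes form a symplectic vector bundle
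over $\RR$, which is trivial. We thus find a smooth path of linear symplectic maps
$M(t)$, $t\in\RR$, with
\[
M(t)\,\partial_{x_1}=\gamma(t),\qquad M(t)\,\partial_{y_1}=\dot\gamma(t).
\]
Write $z=M(t)\zeta$ and $\zeta=(u,v,w)\in\RR\times\RR\times\RR^{2n-2}$. Then
\begin{equation}\label{e:uv}
u=\oo\big(z,\dot\gamma(t)\big),\qquad v=\oo\big(\gamma(t),z\big).
\end{equation}
The bilinear form $b_t(\zeta,\zeta')=\oo\big(M(t)\zeta,\dot M(t)\zeta'\big)$ is
symmetric, as one sees by differentiating $\oo(M\zeta,M\zeta')=\oo(\zeta,\zeta')$.
Moreover $b_t(\zeta,\partial_{x_1})=\oo(z,\dot\gamma(t))=u$. Therefore
\[
b_t(\zeta,\zeta)\,=\,u^2+R_t(v,w),
\]
where $R_t$ is a quadratic form in which $u$ does not occur. Define the
diffeomorphism $\Psi$ of $\RR^{2n+2}$ by
\[
\Psi(z,\rho,t)=(\zeta,r,t),\qquad \zeta=M(t)^{-1}z,\qquad
r=\rho+\tfrac12\,b_t(\zeta,\zeta).
\]
Since $dz=M\,d\zeta+\dot M\zeta\,dt$, we have
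\[
\tfrac12\,\oo(z,dz)+\rho\,dt\,=\,\tfrac12\,\oo(\zeta,d\zeta)+r\,dt ,
\]
and so $\Psi$ is symplectic. Put $\xi=(w,r,t)\in\RR^{2n}$ and
\[
s(v,\xi)\,=\,2r-R_t(v,w).
\]
Then $s\circ\Psi=u^2+2\rho$. Together with \eqref{e:bounds} and \eqref{e:uv} this
shows that on $\Psi(X)$,
\begin{equation}\label{e:parabola}
u\le1,\qquad|v|\le c,\qquad u^2\le s(v,\xi)\le u^2+2\ee .
\end{equation}

\head{Step 3. Aligning the sections}
Let $g_0(s)=-\sqrt{\max(s,1)}$. By \eqref{e:parabola} we have on $\Psi(X)$
\[
|u|\,\le\,-g_0(s)\,\le\,\max(|u|,1)+\ee .
\]
Since $u+\max(|u|,1)\le2$ whenever $u\le1$, it follows that
$0\le u-g_0(s)\le2+\ee$. Choose a smooth function $g$ with $|g-g_0|\le\ee$ and
$|g'|\le\frac12$, and set $H_v(\xi)=g(s(v,\xi))$. Then
\begin{equation}\label{e:slab}
-\ee\,\le\,u-H_v(\xi)\,\le\,2+2\ee\qquad\text{on }\Psi(X).
\end{equation}
We regard $H$ as a Hamiltonian on $\RR^{2n}(\xi)$ with time variable $v$, and
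define its vector field by $\oo(X_{H_v},\cdot)=dH_v$. Its flow $\psi_v$ exists for
all $v\in\RR$. Indeed, consider a trajectory over a bounded interval of $v$. First,
$|dt/dv|=|\partial_rH|\le1$, so $t$ stays bounded. Next,
$|dw/dv|\le\frac12|\nabla_wR_t(v,w)|$ grows at most linearly in $w$, so $w$ stays
bounded. Finally, $|dr/dv|\le\frac12|\partial_tR_t(v,w)|$ is then bounded as well.

Consider the diffeomorphism
\[
\Theta(u,v,\xi)\,=\,\big(u+H_v(\psi_v(\xi)),\,v,\,\psi_v(\xi)\big)
\]
of $\RR^{2n+2}$. This is the usual suspension of a Hamiltonian isotopy, compare
\cite{LM}. With $G(v,\xi)=H_v(\psi_v(\xi))$ we compute
\[
\Theta^*(du\wedge dv+\oo)\,=\,(du+dG)\wedge dv+\oo+dv\wedge dG
\,=\,du\wedge dv+\oo .
\]
The first two components of $\Theta^{-1}(u,v,\xi)$ are $u-H_v(\xi)$ and $v$. By
\eqref{e:parabola} and \eqref{e:slab}, the map $\Theta^{-1}\circ\Psi$ is as
required.
\end{proof}

\head{End of the proof of Theorem \ref{t:21}\,(i)}
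After enlarging $K$ slightly we may assume that $\partial K$ is smooth and
positively curved and that still $a>4c$, where $c=\cH(K)$. Choose $\ee>0$ with
$2c\,(2+3\ee)<a$. An affine symplectic map of $\RR^2$ takes $I\times\RR$ into
$[0,\ee]\times\RR$. We then apply Proposition \ref{p:31}, followed by an area
preserving diffeomorphism of $\RR^2(u,v)$ which takes the rectangle
$[-\ee,2+2\ee]\times[-c,c]$ into $B^2(a)$.
\qed

\head{End of the proof of Theorem \ref{t:21}\,(ii)}
We show that either a linear map squeezes $K$ well enough, or one symplectic plane
of $\RR^{2n}$ can be spared and used for the clock.

The expression $\|v\|=h(v)+h(-v)$ is the length of the interval $\oo(K,v)$, and it
defines a norm. Put
\[
\kappa\,=\,\min\big\{\|e\|\,\|f\|\;\big|\;\oo(e,f)=1\big\},
\]
so that
\begin{equation}\label{e:kappa}
|\oo(v,v')|\,\le\,\|v\|\,\|v'\|/\kappa\qquad\text{for all }v,v'.
\end{equation}
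If $\gamma$ is a loop and $E$ is a measurable set of times with complement $E^c$,
then $-\int_E\dot\gamma=\int_{E^c}\dot\gamma$. The sublinearity of $h$ therefore
gives
\begin{equation}\label{e:subset}
\Big\|\int_E\dot\gamma\,dt\Big\|\,\le\,\ell(\gamma).
\end{equation}
Choose $e,f$ with $\oo(e,f)=1$ and $\|e\|=\|f\|=\sqrt\kappa$, and let $V'$ be the
symplectic complement of their span. Each $z$ decomposes as
\[
z=z'+p\,e+q\,f,\qquad z'\in V',\quad p=\oo(z,f),\quad q=\oo(e,z).
\]
If $K'$ is the image of $K$ under $z\mapsto z'$, then
\begin{equation}\label{e:square}
K\subset K'\times I\times I'
\end{equation}
with intervals $I,I'$ of length $\sqrt\kappa$. In particular $K$ is mapped by a
symplectomorphism into any cylinder of capacity larger than $\kappa$, and so
\begin{equation}\label{e:ck}
\cH(K)\le\kappa .
\end{equation}

Up to here $K$ was arbitrary. As in (i) we may now assume that $\partial K$ is
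smooth and positively curved. Let $c=\cH(K)$. If $\kappa\le40c$ we are done, so
assume that $\kappa>40c$. Let $\gamma=\gamma'+pe+qf$ be a closed characteristic
with $A(\gamma)=c$ and $\ell(\gamma)=2c$. We apply \eqref{e:subset} to the sets
$\{\dot p>0\}$ and $\{\dot q>0\}$ and use \eqref{e:kappa}. For the positive and
negative parts of $\dot p$ and $\dot q$ this yields
\[
\int\dot p_+=\int\dot p_-\le\frac{2c}{\sqrt\kappa},\qquad
\int\dot q_+=\int\dot q_-\le\frac{2c}{\sqrt\kappa}.
\]
Hence $\int h(-\dot p\,e)\,dt=\|e\|\int\dot p_+\le2c$, and in the same way
$\int h(-\dot q\,f)\,dt\le2c$. By sublinearity,
\[
\ell(\gamma')\,\le\,6c .
\]
On the other hand,
\[
A(\gamma)-A(\gamma')=\int p\,dq\,\le\,(\max p-\min p)\int\dot q_+
\,\le\,\frac{4c^2}{\kappa}\,<\,\frac c{10}.
\]
So $A(\gamma')>\frac9{10}c$, and in particular $V'\ne0$. The function $h$ of the
convex body $K'\subset V'$ is the restriction of that of $K$. Formula
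\eqref{e:clarke} thus gives
\[
\cH(K')\,\le\,\frac{(6c)^2}{4\cdot\frac9{10}c}\,=\,10c .
\]
Assertion (ii) now follows from \eqref{e:square} and from assertion (i) for $K'$.
\qed

\section{Proof of Theorem \ref{t:23}}

\noindent
We shall fit a sheared Lagrangian product into $K$. One of its factors is a
multiple of $K\cap L$, which has no symmetry. We therefore begin with a ball
embedding for products of this kind.

\begin{proposition}\label{p:41}
Let $T\subset\RR^n(y)$ be a convex body with $0\in\Int T$, and let
\[
S\,=\,\big\{x\in\RR^n\;\big|\;|\langle y,x\rangle|<1\text{ for all }y\in T\big\}.
\]
Then $c_B(rS\times r'T)\ge2rr'$ for all $r,r'>0$.
\end{proposition}

\noindent
The intervals $T=[-\ee,1]$ show that the constant $2$ is optimal. For $T=-T$ the
constant is $4$ by \cite{OAI}, and the scheme of the following proof is taken from
there: high powers of a conformal map produce a K\"ahler form which contains a
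large ball and has explicit Darboux coordinates. What changes is the planar domain.
The symmetric lens of \cite{OAI} gives momenta of both signs. We use a domain which
is open at the bottom, so that all momenta are non-negative. Like the lens, it is
known from the conformal Skorokhod embedding of the uniform distribution, see
\cite{MP}.

\begin{proof}
Since $c_B(rS\times r'T)=rr'c_B(S\times T)$, it suffices to prove that
\begin{equation}\label{e:goal}
c_B\big(\tfrac\pi2S\times(1+\ee)T\big)\ge\pi\qquad\text{for every }\ee>0 .
\end{equation}
Enlarging $T$ makes $S$ smaller, so we may assume that $T$ is a polytope, with
vertices $v_1,\dots,v_N$.

\head{Step 1. A K\"ahler domain}
For $\zeta=s+it\in\CC$ put
\[
Q(\zeta)=\big|e^{-i\zeta}-1\big|^2=(e^t-\cos s)^2+\sin^2s ,
\]
and let
\[
D=\big\{s+it\;\big|\;|s|<\tfrac\pi2,\ t<\log(2\cos s)\big\}.
\]
The domain $D$ is convex. We have $Q<1$ on $D$ and $Q=1$ on $\partial D$, and the
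only zero of $Q$ in $D$ is $0$. For $z=x+iy\in\CC^n$ write
$z_j=s_j+it_j=\langle v_j,x\rangle+i\langle v_j,y\rangle$, and define
\[
U=\{z\in\CC^n\mid z_j\in D\text{ for all }j\}.
\]
On $U$ we have $x\in\frac\pi2S$ and $\langle v_j,y\rangle<\log2$ for all $j$. Since
$0\in\Int T$, the set $U$ is bounded. Fix $R>0$ with $t_j>-R$ on $U$ for all $j$.
For an integer $k\ge2$ set
\[
\tau(z)=\sum_{j=1}^NQ(z_j)^k,\qquad\Omega=\{z\in U\mid\tau(z)<1\},\qquad
\sigma=\tfrac1k\,dd^c\big(\tau+|z|^2\big),
\]
where $dd^c=\frac i2\partial\bar\partial$. The function $\tau$ is a sum of squared
moduli of holomorphic functions. Hence $\tau$ and $\log\tau$ are plurisubharmonic,
and $\sigma$ is a K\"ahler form. In $U$ the function $\tau$ vanishes only at $0$,
and $\tau=O(|z|^{2k})$ there. Since $\tau\ge1$ on $\partial U$, the sets
$\{z\in U\mid\tau\le b\}$ with $b<1$ are compact.

\head{Step 2. Balls in $(\Omega,\sigma)$}
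We claim that $(\Omega,\sigma)$ contains symplectic balls of every capacity less
than $\pi$. This is a case of the ball principle in \cite[Section 2]{OAI}, whose
proof we recall.

Let $0<\mu<b<1$. Choose a smooth, convex and increasing function $\chi$ on $\RR$
which has slope $b$ near $-\infty$ and equals the exponential function on a
neighbourhood of $[0,\infty[$. Then $\phi=\frac1k\chi(\log\tau)$ is smooth and
plurisubharmonic on $\Omega\setminus\{0\}$. It equals $\tau/k$ outside a compact
subset of $\Omega$, and $\phi\le b\log|z|^2+O(1)$ near $0$. Fix $r_2>0$ with
$\{|z|\le r_2\}\subset\Omega$, and put
\[
\phi_\delta(z)=\mu\log(|z|^2+\delta)-C,\qquad0<\delta\le1,
\]
where $C$ is so large that $\phi_\delta<\phi-1$ on $\{|z|=r_2\}$ for all these
$\delta$. Since $\mu<b$, there is $r_1\in\,]0,r_2[$, independent of $\delta$, such
that $\phi_\delta>\phi+1$ on $\{0<|z|\le r_1\}$. Let $\widetilde{\max}$ be a
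smooth convex function on $\RR^2$ which is non-decreasing in both variables and
equals the maximum where they differ by at least $1$. Replacing $\phi$ by
$\widetilde{\max}(\phi,\phi_\delta)$ on $\{|z|\le r_2\}$, we obtain a smooth
plurisubharmonic function $\tilde\phi$ on $\Omega$ which equals $\phi_\delta$ on
$\{|z|\le r_1\}$.

The forms $\sigma$ and $\tilde\sigma=dd^c(\tilde\phi+|z|^2/k)$ are K\"ahler, and
their potentials differ by a function with compact support in $\Omega$. Moser's
argument, applied to the segment between them, shows that $(\Omega,\sigma)$ and
$(\Omega,\tilde\sigma)$ are symplectomorphic. On $\{|z|<r_1\}$ the form
$\tilde\sigma$ is the pull-back of $\oo$ under
\[
z\,\longmapsto\,\Big(\frac1k+\frac\mu{|z|^2+\delta}\Big)^{1/2}z ,
\]
which is a diffeomorphism onto an open ball of capacity larger than
$\pi\mu r_1^2/(r_1^2+\delta)$. Letting $\delta\to0$ and then $\mu\to1$ proves the
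claim.

\head{Step 3. Darboux coordinates with non-negative momenta}
For $s+it\in D$ with $t>-R$ define
\[
J=Q^k+E_k,\qquad
E_k(s+it)=\int_{-R}^t\big(kQ^{k-1}(1-Q)\big)(s+it')\,dt' .
\]
The path of integration lies in $D$. From $\partial_tQ=e^{2t}+Q-1$ we get
\[
\partial_tJ=kQ^{k-1}e^{2t}\ge0,\qquad\text{and so}\qquad
ds\wedge dJ=\tfrac1k\,dd^cQ^k .
\]
It follows that the map
\[
\Phi\colon\Omega\to\RR^{2n},\qquad\Phi(z)=(x,P(z)),\qquad
P(z)=\frac yk+\sum_{j=1}^NJ(z_j)\,v_j,
\]
satisfies $\Phi^*\oo=\frac1k\sum_i dx_i\wedge dy_i+\sum_jds_j\wedge dJ(z_j)=\sigma$.
It is injective, because $\partial_tJ\ge0$ implies
\[
\big\langle P(x+iy)-P(x+iy'),\,y-y'\big\rangle\,\ge\,|y-y'|^2/k .
\]
Thus $\Phi$ is a symplectic embedding of $(\Omega,\sigma)$.

We next check that $E_k\to0$ uniformly as $k\to\infty$. Let $0<\eta<1$. The
integrand lies in $[0,1]$, and it is at most $k(1-\eta)^{k-1}$ where $Q\le1-\eta$.
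For fixed $s$, the numbers $e^t$ with $1-\eta\le Q\le1$ form a set of measure at
most $2\sqrt\eta$. The corresponding $t\ge-R$ form a set of measure at most
$2e^R\sqrt\eta$. Therefore
\[
0\,\le\,E_k\,\le\,2e^R\sqrt\eta+(R+1)\,k\,(1-\eta)^{k-1},
\]
which gives the uniform convergence.

On $\Omega$ the coefficients $Q(z_j)^k$ are non-negative and their sum is less
than $1$, so $\sum_jQ(z_j)^kv_j\in T$. The remaining terms of $P$ tend to zero
uniformly, since $N$, $R$ and $U$ do not depend on $k$. For large $k$ we thus have
$\Phi(\Omega)\subset\frac\pi2S\times(1+\ee)T$, and \eqref{e:goal} follows from
Step 2.
\end{proof}

Let now $K$ and $L$ be as in Theorem \ref{t:23}. After a linear symplectic change
of coordinates, $L=\{x=0\}$. Put
\[
T=\{y\mid(0,y)\in K\},\qquad r=\tfrac15\,c_L(K),
\]
and let $S$ be associated with $T$ as in Proposition \ref{p:41}. For any path
$\gamma$ let $A'(\gamma)=\int_\gamma\langle x,dy\rangle$. Both $A'$ and $\ell$ are
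invariant under translations along $L$. On chords $A'=A$, so every chord satisfies
\begin{equation}\label{e:quadratic}
A'(\gamma)\,\le\,\ell(\gamma)^2/(20r).
\end{equation}
For chords which stay close to $L$, this quadratic inequality improves to a linear
one.

\begin{lemma}\label{l:42}
Every chord $\gamma$ contained in $rS\times\RR^n$ satisfies
$A'(\gamma)\le\frac12\ell(\gamma)+r$.
\end{lemma}

\begin{proof}
For each $\xi\in rS$ there is $\eta\in\RR^n$ with $h(\xi,\eta)\le r$. Indeed, on
$L$ the functional $-\langle y,\xi\rangle$ is bounded above by $r$ times the gauge
function of $K$. By the Hahn--Banach theorem it extends, with the same bound, to a
functional
$\langle x,\eta\rangle-\langle y,\xi\rangle=\oo\big((x,y),(\xi,\eta)\big)$.

Cut $\gamma$ into arcs $\gamma_1,\dots,\gamma_m$ of length at most $2r$, where
$m\le\ell(\gamma)/(2r)+1$. Let $x_0=0,x_1,\dots,x_m=0$ be the $x$-components of
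their end points. Since $S=-S$, we can choose vectors
\[
w_i^\pm=(\pm x_i,\eta_i^\pm)\quad\text{with}\quad h(w_i^\pm)\le r,
\]
and we put $a_i^\pm=\frac12\langle x_i,\eta_i^\pm\rangle$. Note that
$a_0^\pm=a_m^\pm=0$.

Attach to $\gamma_i$ an initial segment with displacement $w_{i-1}^+$ and a final
segment with displacement $w_i^-$. This gives a chord of length at most $4r$, and
so by \eqref{e:quadratic},
\[
a_{i-1}^++A'(\gamma_i)+a_i^-\,\le\,\tfrac45r .
\]
The path which starts at $0$ and runs first through $w_i^-$ and then through
$w_i^+$ is a chord of length at most $2r$, and so
\[
-a_i^--a_i^+\,\le\,\tfrac15r .
\]
Summing both inequalities over $i=1,\dots,m$ we find
$A'(\gamma)\le mr\le\frac12\ell(\gamma)+r$.
\end{proof}

A linear inequality of this type produces a Lagrangian graph. The function used
for this is an action potential, as in the theory of Ma\~n\'e's critical value
\cite{CIPP}.

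\begin{lemma}\label{l:43}
For every $r'\in\,]0,r[$ there is a smooth function $F$ on $r'S$ such that
$(x,-\nabla F(x))\in\frac12K$ for all $x\in r'S$.
\end{lemma}

\begin{proof}
For $x\in rS$ let
\[
F_0(x)\,=\,\inf_\gamma\big(\tfrac12\ell(\gamma)-A'(\gamma)\big),
\]
where $\gamma$ runs over the paths in $rS\times\RR^n$ from $L$ to
$\{x\}\times\RR^n$. Such a path is completed to a chord by a segment with
displacement $(-x,0)$. Lemma \ref{l:42} therefore shows that
$F_0(x)\ge-r-\frac12h(-x,0)$, so $F_0$ is finite. Attaching instead a segment with
displacement $(\xi,\eta)$, we see that
\begin{equation}\label{e:sub}
F_0(x+\xi)-F_0(x)+\big\langle x+\tfrac12\xi,\eta\big\rangle\,\le\,
\tfrac12h(\xi,\eta)
\end{equation}
whenever $x,x+\xi\in rS$ and $\eta\in\RR^n$. The case $\eta=0$ shows that $F_0$ is
Lipschitz. Let $F$ be the convolution of $F_0$ with a smooth, even probability
density whose support is so small that $F$ is defined on $r'S$. The last term on
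the left of \eqref{e:sub} is affine in $x$. Hence $F$ also satisfies \eqref{e:sub}
on $r'S$. Replacing $(\xi,\eta)$ by $t(\xi,\eta)$, dividing by $t$ and letting
$t\to0^+$, we obtain
\[
\oo\big((x,-\nabla F(x)),(\xi,\eta)\big)
=\langle\nabla F(x),\xi\rangle+\langle x,\eta\rangle\,\le\,\tfrac12h(\xi,\eta)
\]
for all $(\xi,\eta)$. This means that $(x,-\nabla F(x))\in\frac12K$.
\end{proof}

\head{End of the proof of Theorem \ref{t:23}}
The symplectic shear $(x,y)\mapsto(x,y-\nabla F(x))$ embeds $r'S\times\frac12T$
into $\frac12K+\frac12K=K$. Proposition \ref{p:41} gives $c_B(K)\ge r'$, and $r'<r$
was arbitrary.
\qed

\head{Proof of Corollary \ref{c:24}}
(i) We may assume that $0\in\Int K$. The subspace $L=\{(z,\iota z)\}$ of $\RR^{4n}$
is Lagrangian. Its chords are the paths $(\gamma_1,\iota\gamma_2)$ for which
$\gamma_1$ and $\gamma_2$ have the same initial point and the same end point. Since
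$\iota^*\oo=-\oo$, the length and the action of such a chord with respect to
$K\times\iota K$ are
\[
\int\big(h(\dot\gamma_1)+h(-\dot\gamma_2)\big)\,dt\qquad\text{and}\qquad
A(\gamma_1)-A(\gamma_2).
\]
These are the length and the action of the loop which follows $\gamma_1$ forwards
and $\gamma_2$ backwards. By \eqref{e:clarke} we have
$c_L(K\times\iota K)\ge\cH(K)$, and Theorem \ref{t:23} applies.

\smallskip\noindent
(ii) Translate $K$ so that its shadow $P\subset\RR^{2n}/L$ satisfies
$-P\subset\alpha P$. Then $0\in\Int P$, and after a further translation along $L$
we have $0\in\Int K$. For $v\in L$ the functional $\oo(\cdot,v)$ descends to
$\RR^{2n}/L$, and so $h(-v)\le\alpha h(v)$. A chord $\gamma$ with displacement
$v\in L$ has $h(v)\le\ell(\gamma)$. Closing it by a segment in $L$ thus gives a
loop of the same action and of length at most $(1+\alpha)\ell(\gamma)$. Hence
$\cH(K)\le(1+\alpha)^2c_L(K)$, and the claim follows from Theorems \ref{t:23} and
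\ref{t:11}.
\qed

\section{Measuring convex bodies by linear shadows and by sections}

\noindent
Let $\pr\colon\RR^{2n}\to\RR^2(x_1,y_1)$ be the projection. For centrally symmetric
bodies, the least area of $\pr(MK)$ over all linear symplectic maps $M$ is at most
$4c_Z(K)$, see \cite{GO}. Gluskin and Ostrover did not expect their linear
estimates to match without symmetry. The following example confirms this.

For $z\in\CC^n$ let $f_z(t)=\sum_{k=1}^nz_ke^{-ikt}$, and put
\[
K_n\,=\,\{z\in\CC^n\mid\re f_z(t)\le1\text{ for all }t\}.
\]
The map $z\mapsto1-\re f_z$ identifies this convex body with the set of
non-negative trigonometric polynomials of degree at most $n$ and mean value $1$.

\begin{corollary}\label{c:51}
For $n\ge2$ we have $c_Z(K_n)\le40\pi/\log n$, while $\area\pr(MK_n)>2$ for every
linear symplectic map $M$.
\end{corollary}

\begin{proof}
Consider the loop $\gamma(t)=(e^{ikt}/k)_{k=1,\dots,n}$, $t\in[0,2\pi]$. Since
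$\oo(z,\dot\gamma(t))=\re f_z(t)$, its length is at most $2\pi$. Its action is
$\pi\sum_k1/k>\pi\log n$. So $\cH(K_n)\le\pi/\log n$, and Theorem \ref{t:11} gives
the first claim.

If $|z|=1$, then $\frac12|1\mp f_z|^2$ are non-negative trigonometric polynomials
of degree at most $n$ and mean value $1$. They correspond to points $z^\pm\in K_n$
with $z^+-z^-=2z$. Hence $K_n-K_n\supset B^{2n}(4\pi)$. For $P=\pr(MK_n)$ the
linear case of the Nonsqueezing Theorem yields $\area(P-P)\ge4\pi$. Since
$\area(P-P)\le6\area P$ for planar convex bodies \cite{RS}, we get
$\area P\ge2\pi/3>2$.
\end{proof}

\noindent
The example was suggested by the logarithmic gap between the cut norm and the
maximum acyclic subgraph problem \cite{CMM}.

We finally return to the sections by the discs $D_x=B^2(\pi)\times\{x\}$. For
$a\in\,]0,\pi]$ define
\[
\sigma_{\mathrm{conv}}(a)\,=\,\inf_K\,\sup_x\,\area(K\cap D_x),
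\]
where $K$ runs over the convex bodies in $Z^{2n}(\pi)$, for all $n\ge2$, with
$\cH(K)\ge a$. Among these are the convex hulls of all symplectic images of
$B^{2n}(a)$ in $Z^{2n}(\pi)$. For the images themselves, McDuff asked for a lower
bound and whether the infimum tends to $\pi$ with $a$; by \cite{S} it vanishes
identically. For convex sets both answers are positive.

\begin{proposition}\label{p:52}\
\begin{itemize}
\item[(i)] $\sigma_{\mathrm{conv}}(a)\ge a^2/16$.
\item[(ii)] $\sigma_{\mathrm{conv}}(a)\to\pi$ as $a\to\pi$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $K$ be as above. We use the norm $\|\cdot\|$ and the number $\kappa$ of Section
3. By \eqref{e:ck} we have $\kappa\ge a$. Every Euclidean unit vector
$e\in\RR^2(x_1,y_1)$ satisfies $h(e)\le1$.

\smallskip\noindent
(i) For such $e$, inequality \eqref{e:kappa} gives $\oo(\frac a2e,v)\le\|v\|$ for
all $v$, that is, $\frac a2e\in K-K$. So $K$ contains two segments of Euclidean
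length $a/2$, parallel to the $x_1$-axis and to the $y_1$-axis. Their Minkowski
average is a square of side $a/4$ in a single section $K\cap D_x$.

\smallskip\noindent
(ii) Let $e_1,\dots,e_m$ be the consecutive edge vectors of a positively oriented
regular $m$-gon with unit sides in $\RR^2(x_1,y_1)$. Let $W\subset(\RR^{2n})^m$
consist of the tuples $(z_1,\dots,z_m)$ whose members have the same component in
$\RR^{2n-2}$. Define $\delta\in[0,1]$ by
\begin{equation}\label{e:delta}
\max_{W\cap K^m}\,\sum_j\oo(z_j,e_j)\,=\,m(1-\delta).
\end{equation}
The subspace $W$ meets the interior of $K^m$. By the Hahn--Banach theorem, the
functional in \eqref{e:delta} extends from $W$ to a functional with the same
maximum on $K^m$. This means that there are $v_j\in\{0\}\times\RR^{2n-2}$ with
\[
\sum_jv_j=0,\qquad\sum_jh(e_j+v_j)=m(1-\delta).
\]
For $s\in[0,1]$ let $\gamma_s$ be the closed polygon with edges $e_j+sv_j$. By
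convexity, $\ell(\gamma_s)\le m(1-s\delta)$. Applying \eqref{e:subset} to
$\gamma_0$ and $\gamma_1$ shows that $\|v_1+\dots+v_j\|\le2m$ for all $j$. By
\eqref{e:kappa}, the polygon with edges $v_j$ therefore has action at least
$-2m^3/a$, and so
\[
A(\gamma_s)\,\ge\,\frac m{4\tan(\pi/m)}-\frac{2m^3s^2}a .
\]
Formula \eqref{e:clarke} implies that
$4aA(\gamma_s)\le\ell(\gamma_s)^2\le m^2(1-s\delta)$. With $s=\delta/(16m)$ we
arrive at
\[
\delta^2\,\le\,32m\Big(1-\frac a{m\tan(\pi/m)}\Big).
\]
Since $m\tan(\pi/m)=\pi+O(m^{-2})$, the right side tends to $0$ if $a\to\pi$ and
$m\to\infty$ slowly enough. By \eqref{e:delta} there is a section $K\cap D_x$ whose
support function has mean value $1-\delta$ over $m$ equally spaced directions. This
support function is $1$-Lipschitz and at most $1$. It therefore tends to $1$
uniformly, at a rate independent of $K$ and $n$, and the area of the section tends
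to $\pi$.
\end{proof}

\end{document}
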